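\documentclass{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}\newcommand{\LL}{\mathbb L}\newcommand{\JJ}{\mathbb J}
\newcommand{\W}{\mathcal W}\newcommand{\fg}{\mathfrak g}\newcommand{\fm}{\mathfrak m}
\newcommand{\fh}{\mathfrak h}\newcommand{\bw}{\boldsymbol\omega}
\newcommand{\FM}{\mathsf{FM}}\newcommand{\Cyc}{\overline{\mathrm{Cyc}}}
\newcommand{\tD}{\tilde\Delta}\newcommand{\IBL}{\mathrm{IBL}_\infty}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Str}{Str}\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Div}{Div}\DeclareMathOperator{\gr}{gr}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Conj}[Thm]{Conjecture}
\numberwithin{equation}{section}

\title{String topology, wheel graphs and Reidemeister torsion}
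\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The Naef--Willwacher model for the string cobracket of a closed oriented manifold contains a one-loop term, given by a series of configuration space integrals. We compute this term for every manifold: it is the logarithm of Reidemeister torsion, expanded at the trivial local system. This gives a formula for the cobracket that involves no such integrals and is defined over $\Q$. We deduce that the resulting Lie bialgebra is a homotopy invariant, whatever the fundamental group. In dimension at least four so is the underlying $\IBL$-structure. On the other hand, in every dimension at least three the Lie bialgebra fails to be an invariant of the real homotopy type.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a closed connected oriented smooth manifold of dimension $n\geq2$. The string bracket and cobracket of Chas and Sullivan make the reduced $S^1$-equivariant homology of the free loop space $LM$ a Lie bialgebra. Iterated integrals compare it with an algebraic object. Let $\A$ be the completed tensor algebra on the desuspended reduced real homology of $M$. A \emph{Chen model} of $M$ consists of a differential $\partial$ on $\A$ and a formal flat connection $\bw$ on $M$ with values in $\A$. It yields a map
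\begin{equation}\label{eq:chen}
\bar H^{S^1}_\bullet(LM)\longrightarrow H^{-\bullet}(\Cyc,\partial),
\end{equation}
where $\Cyc$ is the space of series of nonempty cyclic words in $\A$.

The Poincar\'e pairing gives $\Cyc$ a bracket and a cobracket, but for $H^1(M)\ne0$ the cobracket needs a correction. A propagator $K$ determines a Chen model $\bw_K$ and a series of wheel integrals
\begin{equation}\label{eq:W}
W_K=\sum_{k\geq2}\frac{(-1)^{k-1}}{k}\big\la (K\bw_K)^k\big\ra\in\Cyc^{\,0},
\end{equation}
whose $k$-th term is an integral over the configuration space of $k$ points. The corrected cobracket is
\begin{equation}\label{eq:delta}
\delta_W(a)=\Div X_a+X_a(\tD W),\qquad W=W_K.
\end{equation}
The notation is explained in section \ref{sec:notation}. The following theorem is due to Naef and Willwacher. Cieliebak and Volkov proved it independently for smooth propagators, which are the ones we use.

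\begin{Thm}[{\cite[Theorem 1.4]{NW}, \cite[Theorem 1.1]{CV2}}]\label{thm:NW}
The necklace bracket and $\delta_{W_K}$ make $\fh(M):=H(\Cyc,\partial)$ an involutive Lie bialgebra, induced by an $\IBL$-structure on $\Cyc$. The map \eqref{eq:chen} respects brackets and cobrackets.
\end{Thm}

The series $W_K$ is the one-loop part, called $Z_1$ in \cite{NW}, of the partition function of \cite{CW}. It is the one ingredient of Theorem \ref{thm:NW} that is not supplied by the real homotopy type. Naef and Willwacher note that they have no example in which it can be computed and is nontrivial.

\subsection{Statement of results}
We determine $W_K$ for all $M$. Let $\hat R=H^0(\A)$, which by Chen's theorem is the completed real group algebra of $\pi_1M$. Let $\W$ be the quotient of $H^0(\Cyc)$ by the words of length one. The cobracket on $\fh(M)$ depends only on the class of $W$ in $\W$. A Chen model provides a complex of free $\hat R$-modules on a basis of $H^\bullet(M)$, and a quasi-isomorphism from it to the twisted simplicial cochains of $M$. The torsion of this map has a logarithm $\log\tau(\bw)\in\W$.

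\begin{Thm}\label{thm:A}
For every $M$ and every propagator $K$ we have $W_K=-\log\tau(\bw_K)$ in $\W$.
\end{Thm}

This removes the propagator from Theorem \ref{thm:NW}. Call a Chen model \emph{symplectic} if $\partial$ is quadratic on the generator corresponding to the fundamental class.

\begin{Thm}\label{thm:B}
Let $\bw$ be any symplectic Chen model of $M$, and let $W$ represent $-\log\tau(\bw)$. Then $H(\Cyc,\partial)$, with the necklace bracket and $\delta_W$, is isomorphic to $\fh(M)$, compatibly with \eqref{eq:chen}. Moreover, $\fh(M)$ has a rational form that can be computed from a triangulation.
\end{Thm}

Next we determine how $\fh(M)$ depends on $M$. Let $f:M'\to M$ be a map of degree one that is an isomorphism on real cohomology. It is then a quasi-isomorphism on cochains with coefficients in $\hat R$, and has a torsion $\log\tau(f)\in\W$.

\begin{Thm}\label{thm:C}
The Lie bialgebra $\fh(M')$ is obtained from $\fh(M)$ by replacing $W$ with $W-\log\tau(f)$. If $f$ is a homotopy equivalence, simple or not, then $\log\tau(f)=0$ and $\fh(M')\cong\fh(M)$. If in addition $n\geq4$, the two $\IBL$-structures are homotopy equivalent.
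\end{Thm}

No condition on the fundamental group is needed. There is no conflict with the failure of homotopy invariance for lens spaces \cite{Naef,Sumoto}, since there $\hat R=\R$. In contrast, homotopy type cannot be weakened to real homotopy type.

\begin{Thm}\label{thm:D}
For each $n\geq3$ there are infinitely many closed oriented $n$-manifolds with an integral homology equivalence to $S^1\times S^{n-1}$ whose Lie bialgebras $\fh$ are pairwise non-isomorphic.
\end{Thm}

We also obtain closed formulas. For instance, for zero-surgery on a knot with Alexander polynomial $\Delta$,
\begin{equation}\label{eq:knot}
W_K=2\log\frac{\sinh(x/2)}{x/2}-\log\Delta(e^x)\quad\text{in }\W=\R[[x]]/(\R+\R x).
\end{equation}

The closest earlier work is that of Naef and Safronov \cite{NS}. They recover the Dennis trace of the simple homotopy type from configurations of two points, and show that the loop coproduct is a simple homotopy invariant. Theorem \ref{thm:A} is a de Rham counterpart. It evaluates the graph integrals themselves and gives $\log\tau$, whereas the Dennis trace is $d\log\tau$. Naef and Stoll \cite{NSt} study one-loop terms for families with simply connected fibres.

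That a one-loop term should be a torsion is a familiar principle from Chern--Simons theory \cite{Witten}. Versions of it are known for cellular BF theory \cite{Mnev,CMR} and for related invariants of $3$-manifolds \cite{GH,Lescop,KS}. Our proof uses Kontsevich's involution \cite{K2} and a propagator that follows a gradient flow, in the spirit of \cite{HL}. It does not use the Cheeger--M\"uller theorem. The description of cobrackets by divergences and Jacobians is taken from \cite{AKKN}.

\section{Notation and recollections}\label{sec:notation}

\subsection{Conventions}
Gradings are cohomological, commutators are graded, and signs follow the Koszul rule. Maps and tensor products of completed objects are continuous and completed. We write $\Omega$ for the smooth forms on $M$. Forms are regarded as multiplication operators and products as compositions, so the exterior derivative of $\alpha$ is $[d,\alpha]$.

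\subsection{Torsion}\label{sec:torsion}
Let $R=\R\oplus\fm$ be a finite-dimensional associative algebra with nilpotent ideal $\fm$, and let $\fg\subset\fm$ be a Lie subalgebra. Put
\[
\W_R=R/(\R+\fg+[R,R]).
\]
Traces over $R$ are always taken in $\W_R$. For an invertible matrix $g$ over $R$ with reduction $\bar g$ modulo $\fm$, put $\ell(g)=\operatorname{tr}\log(\bar g^{-1}g)$. By the Campbell--Hausdorff formula this defines a homomorphism $K_1(R)\to\W_R$. It kills real matrices and $\exp\fg$.

Applying $\ell$ to Whitehead torsion defines $\log\tau(u)\in\W_R$ for a quasi-isomorphism $u$ of finite complexes of based free right $R$-modules. We normalize it to be $\sum_j(-1)^j\ell(u^j)$ for an isomorphism. We use the following standard properties \cite{Milnor}. It is homotopy invariant, additive under composition, and additive over the graded pieces of a based filtered quasi-isomorphism. It vanishes if the complexes and the map are defined over $\R$. It also vanishes on maps induced by simple homotopy equivalences, for local systems with holonomy in $\exp\fg$.

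Let $\omega\in\Omega^1\otimes\fg$ be flat, so that $[d,\omega]=-\omega^2$. Put $D=d+\omega$, acting on $\Omega_R=\Omega\otimes R$. Integration over the simplices of a smooth triangulation, using parallel transport within each simplex, is a quasi-isomorphism $I:(\Omega_R,D)\to C^\bullet(M;\omega)$. For a quasi-isomorphism $\iota$ from a finite based complex to $(\Omega_R,D)$ we set $\log\tau(\iota)=\log\tau(I\iota)$. This does not depend on the triangulation. It is unchanged by gauge transformations with values in $\exp\fg$.

\subsection{Kernels and wheels}
Let $\FM_M(k)$ be the compactified configuration space of $k$ points \cite{AS}, a compact manifold with corners. A \emph{kernel operator} is an operator $A$ on $\Omega$ of the form $(A\beta)(x)=\int_y a(x,y)\beta(y)$, with $a$ a smooth form on $\FM_M(2)$. We call $A$ \emph{finite} if $a$ lies in the algebraic tensor product $\Omega\otimes\Omega$. By Stokes' theorem,
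\[
[d,A]=\sigma(A)+A'.
\]
Here $A'$ is the kernel operator given, up to sign, by the derivative of $a$. The form $\sigma(A)$ is, up to sign, the integral of $a$ over the fibres of the sphere bundle $\partial\FM_M(2)\to M$. It vanishes if $A$ has degree $-2$.

A \emph{parametrix} is a kernel operator $K$ of degree $-1$ with
\[
[d,K]=1-S,\qquad S\text{ finite}.
\]
A \emph{propagator} is a parametrix that is symmetric for the intersection pairing, such that $S$ projects onto a space of representatives of $H^\bullet(M)$ and $K^2=KS=SK=0$. Propagators exist \cite{CM,CV1}.

For $k\geq2$, kernel operators $A_j$ and forms $\alpha_j\in\Omega_R$, define
\[
\la A_1\alpha_1\cdots A_k\alpha_k\ra=\pm\int_{\FM_M(k)}a_1(x_1,x_2)\alpha_1(x_2)\cdots a_k(x_k,x_1)\alpha_k(x_1)\in\W_R .
\]
The sign depends only on $n$ and the degrees. It is the one for which this is the supertrace of the composite when all kernels are smooth on $M\times M$. The expression is graded cyclically symmetric. By Fubini's theorem it equals the supertrace $\Str$ as soon as one $A_j$ is finite. With values in cyclic words, the same definition gives \eqref{eq:W}.

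\subsection{Chen models}\label{sec:chen}
Choose a homogeneous basis $e_a$ of $H^{>0}(M)$ whose top element has integral one. Let $\A$ be the completed free algebra on generators $x^a$ of degree $1-|e_a|\leq0$, and $\LL\subset\A$ the completed free Lie algebra. Write $\mu$ for the generator of degree $1-n$ and $V$ for the span of the others.

A \emph{Chen model} \cite{Chen} is a differential $\partial$ on $\LL$ without linear part, together with an element $\bw\in\Omega\otimes\LL$ of degree one such that
\begin{equation}\label{eq:MC}
[d+\partial,\bw]+\bw^2=0,\qquad \bw=\sum_ae_ax^a+(\text{longer words}).
\end{equation}
Here $e_a$ stands for a representing form. The quadratic part $\varpi\in[V,V]$ of $\partial\mu$ is the Poincar\'e pairing, and the model is symplectic if $\partial\mu=\varpi$.

A propagator defines a Chen model by the recursion $\bw_K=\sum e_ax^a-K(\bw_K^2)$, with $e_a$ in the image of $S$. Since $\partial\mu=\pm\int_M\bw_K^2$, the symmetry of $K$ and the relations $K^2=KS=0$ show that it is symplectic.

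The constructions of section \ref{sec:torsion} apply to the quotients $R$ of $\hat R=H^0(\A)$ by powers of the augmentation ideal, with $\fg$ the image of $\LL^0$. The inverse limit of the spaces $\W_R$ is $\W$. We pass to this limit without comment.

For $F$ in the augmentation ideal of $\A$, write $F=\sum_aF_ax^a$. Let $\omega,\omega_a\in\Omega\otimes\hat R$ be the images of $\bw$ and $\bw_a$. Then $\omega$ is a flat connection, and \eqref{eq:MC} gives
\begin{equation}\label{eq:min}
D(1)=\sum_a\omega_ax^a,\qquad D(\omega_b)=-\sum_a(-1)^{|e_a|}\omega_a(\partial x^a)_b .
\end{equation}
So $1$ and the $\omega_a$ are a basis of a subcomplex of $(\Omega\otimes\hat R,D)$. Its inclusion is a quasi-isomorphism, since this holds modulo the augmentation ideal. We define $\log\tau(\bw)$ to be the torsion of this inclusion.

\subsection{The Lie bialgebra of cyclic words}\label{sec:bialg}
Let $|\A|$ be the quotient of $\A$ by commutators, so that $\Cyc=|\A|/\R$. Fix a symplectic model. A cyclic word $a$ has a Hamiltonian derivation $X_a$. It kills $\mu$, and sends a generator in $V$ to the cyclic derivative of $a$ with respect to the $\varpi$-dual generator. The necklace bracket is $\{a,b\}=X_a(b)$, and $\partial$ is a derivation of it.

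Let $F$ be a derivation or an automorphism of $\A$. Its Jacobian matrix $\JJ(F)$ has entries in $\A\otimes\A^{\rm op}$. The $(a,b)$ entry is the sum, over all occurrences of $x^b$ in $F(x^a)$, of the left subword tensor the right subword. For a derivation put $\Div X=\str\JJ(X)\in|\A|\otimes|\A|$. Then $a\mapsto\Div X_a$ is the necklace cobracket. Let $\tD:\A\to\A\otimes\A^{\rm op}$ be the algebra map with $\tD x^a=x^a\otimes1-1\otimes x^a$. This explains \eqref{eq:delta}, which we read in $\Cyc\otimes\Cyc$.

Let us relate this to the form in which Theorem \ref{thm:NW} is stated in \cite[sections 7 and 9]{NW} and \cite{CV1,CV2}. There the necklace structure is twisted by a Maurer--Cartan element, a sum of integrals over trivalent ribbon graphs. By counting form degrees, a graph of loop order $l$ with leaves $\alpha_j\in H^{>0}(M)$ contributes only if
\begin{equation}\label{eq:degree}
\sum_j(|\alpha_j|-1)=(3-n)(l-1).
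\end{equation}
The trees give $\partial$. The only other graphs that affect the operations on cohomology are the annuli. An annulus is a polygon with $k\geq2$ vertices, each carrying a tree on the inner or the outer side. Summing over the trees at a vertex gives $\bw_K$, and summing over the two sides gives $\tD\bw_K$. The polygon has $2k$ symmetries, so the annuli sum to $\frac12\tD W_K$. The twisted cobracket is therefore $\frac12\Div X_a+X_a(\frac12\tD W_K)$. We drop the overall constant. The Koszul signs used here are left implicit in \cite{NW}.

Changing $W$ by a word of length one does not change $\delta_W$. Changing it by a $\partial$-boundary changes $\delta_W$ by a null-homotopic map, because $\partial$ is a derivation of the bracket and commutes with $\tD$. Hence only the class of $W$ in $\W$ matters on cohomology.

\section{Wheels and torsion for a nilpotent flat connection}

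In this section and the next, $R$, $\fg$ and $\omega$ are as in section \ref{sec:torsion}. The operator $K$ is any parametrix, not necessarily symmetric.

\subsection{The torsion of a parametrix}
Put $U=1+K\omega$, $\tilde U=1+\omega K$ and $Y=\omega U^{-1}$. Then
\begin{equation}\label{eq:ids}
UD=dU+S\omega,\qquad [d,Y]=-YSY,\qquad [D,U^{-1}K]=1-U^{-1}S\tilde U^{-1}.
\end{equation}
Indeed, flatness says $\omega D=-d\omega$, so $UD=D-(1-S-dK)\omega$. This is the first identity. Multiplying it by $Y$ on the left and $U^{-1}$ on the right gives the second. The third follows from $U^{-1}K=K\tilde U^{-1}$ and $UDK+KD\tilde U=U\tilde U-S$.

\begin{Lem}\label{lem:sub}
Let $E=F_0\supset\dots\supset F_m=0$ be a filtered complex of vector spaces whose graded pieces have finite-dimensional cohomology. Every finite-dimensional graded subspace $X$ lies in a finite-dimensional subcomplex $C$ such that $\gr C\to\gr E$ is a quasi-isomorphism.
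\end{Lem}
\begin{proof}
For $m=1$, split $E$ into its cohomology and two-term acyclic complexes. In general, choose such a subcomplex of $F_0/F_1$ containing the image of $X$, and lift it to a graded subspace $C_0\subset F_0$. By induction choose $C_1\subset F_1$ containing $(X+C_0+dC_0)\cap F_1$. Take $C=C_0+C_1$.
\end{proof}

Choose a finite-dimensional quasi-isomorphic subcomplex $C\subset\Omega$ containing the image of $S$. By \eqref{eq:ids}, the differential
\[
D^K:=UDU^{-1}=d+SY
\]
preserves $C_R=C\otimes R$. The injection
\[
\iota_K=U^{-1}:(C_R,D^K)\longrightarrow(\Omega_R,D)
\]
is a quasi-isomorphism, since it is one modulo $\fm$. Its torsion does not depend on $C$. Indeed, any two choices lie in a third, and for $C\subset C'$ the quotient $C'_R/C_R$ is acyclic with differential $d$. Put
\[
W_K(\omega)=\sum_{k\geq2}\frac{(-1)^{k-1}}k\la(K\omega)^k\ra,\qquad
\Phi(K,\omega)=W_K(\omega)+\log\tau(\iota_K).
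\]

\begin{Thm}\label{thm:general}
For every parametrix and every flat $\omega\in\Omega^1\otimes\fg$ we have $\Phi(K,\omega)=0$.
\end{Thm}

We show here that $\Phi$ is independent of $K$ and of the gauge. In section \ref{sec:morse} we evaluate it for one choice.

\subsection{Stokes' formula}
\begin{Lem}\label{lem:stokes}
Let $L$ be a kernel operator of degree $-2$. Consider a word $A_1\alpha_1\cdots A_k\alpha_k$ with $k\geq2$, in which all $A_j$ equal $K$, except that at most one may equal $L$. If $k=2$ and $L$ occurs, assume $\alpha_1=\alpha_2=\omega$. Then
\[
\la[d,A_1\alpha_1\cdots A_k\alpha_k]\ra=0.
\]
Here the commutator is expanded by the Leibniz rule and $[d,K]=1-S$. For $k=2$, the terms in which $K$ is replaced by $1$ are omitted.
\end{Lem}
\begin{proof}
Apply Stokes' theorem on $\FM_M(k)$. The interior gives all terms except those in which $K$ is replaced by $1$. The boundary faces are indexed by the sets $J$ of at least two colliding points. Such a face fibres over a smaller configuration space, with fibre of dimension $n(|J|-1)-1$. Along the fibre, the integrand depends only on the directions of the edges inside $J$.

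Suppose $J$ is a proper subset. It spans at most $|J|-1$ edges, whose directions range over a space of dimension at most $(n-1)(|J|-1)$. So the face contributes zero unless $J$ is a pair of neighbours. In that case it gives the word with the corresponding $A_j$ replaced by $\sigma(A_j)$, and $\sigma(K)=1$, $\sigma(L)=0$. The sign depends only on the degrees. It is the sign of the Leibniz rule, as one sees by taking the other kernels smooth: the formula then says that $\Str[d,T]=0$ for a smoothing operator $T$.

Suppose all points collide at $x$. Up to a null set, the fibre is the space of edge vectors
\[
\{(v_1,\dots,v_k)\in(T_xM)^k\setminus0\ :\ \textstyle\sum v_j=0\}/\R_{>0}.
\]
If two edges carry $K$, exchange their vectors. This multiplies the orientation by $(-1)^n$. It multiplies the integrand by $(-1)^{n-1}$, since it exchanges two forms of degree $n-1$. So the integral vanishes. The edges keep their orientations, so no symmetry of $K$ is needed. In the remaining case $k=2$, the integrand has the factor $\omega^2$, which is zero in $\W_R$.
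\end{proof}

\subsection{Invariance}
A dot denotes the derivative in a parameter $t$.

\begin{Lem}\label{lem:var}
Let $\iota_t:(C_R,D^C_t)\to(\Omega_R,D)$ be a smooth family of injective quasi-isomorphisms. Suppose that $\dot\iota=\iota N+Dh+hD^C$, where $N$ is an endomorphism of $C_R$ with entries in $\fm$. Then $\frac d{dt}\log\tau(\iota)=\str N$.
\end{Lem}
\begin{proof}
Differentiating $D\iota=\iota D^C$ and using injectivity gives $\dot D^C=D^CN-ND^C$. Hence the solution of $\dot\gamma=-N\gamma$, $\gamma_0=1$, is an isomorphism $(C_R,D^C_0)\to(C_R,D^C_t)$. The derivative of $\iota\gamma$ is $Dh\gamma+h\gamma D_0^C$, so $\iota\gamma$ is constant up to homotopy. Finally, $\frac d{dt}\log\tau(\gamma)=-\str N$.
\end{proof}

\begin{Prop}\label{prop:inv}
The element $\Phi(K,\omega)$ does not depend on $K$. It is invariant under gauge transformations $e^\xi$ with $\xi\in\Omega^0\otimes\fg$.
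\end{Prop}
\begin{proof}
We first claim that two parametrices satisfy
\[
K'-K=F+[d,L]
\]
with $F$ finite and $L$ a kernel operator of degree $-2$. The finite operator $S-S'$ is zero on cohomology. By the K\"unneth formula it equals $[d,F_1]$ with $F_1$ finite. So the kernel of $K'-K-F_1$ is closed, with zero fibre integral on the boundary. By the Gysin sequence its class comes from $M\times M$, and hence from $\Omega\otimes\Omega$. This proves the claim.

It now suffices to show $\dot\Phi=0$ in three cases. In each we write $\iota=\iota_K$, with $C$ chosen independently of $t$, and use
\[
\dot W=\sum_{m\geq1}(-1)^m\big\la(\dot K\omega+K\dot\omega)(K\omega)^m\big\ra .
\]

\emph{Case 1: $\dot K=F$.} Take $C$ to contain the image of $F$. Since $\Str(F\omega)=0$ in $\W_R$, we get $\dot W=\Str(FY)$. Also $\dot\iota=-\iota FY$. Lemma \ref{lem:var} with $N=-FY$ gives $\dot\Phi=0$.

\emph{Case 2: $\dot K=[d,L]$.} Here $S$ is constant. Put $a_0=0$, and for $m\geq1$
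\[
a_m=\sum_{i+j=m}\la L(\omega K)^i\omega^2(K\omega)^j\ra,\qquad
s_m=\sum_{i+j=m-1}\la L(\omega K)^i\omega S\omega(K\omega)^j\ra .
\]
We have $[d,\omega K]=-\omega^2K-\omega(1-S)$. So Lemma \ref{lem:stokes}, applied to $L\omega(K\omega)^m$, gives
\[
\la[d,L]\omega(K\omega)^m\ra=a_m+a_{m-1}-s_m .
\]
The $a_m$ cancel in the alternating sum, leaving $\dot W=\Str(LYSY)$. On the other hand, the second identity of \eqref{eq:ids} gives
\[
[d,L]Y=D^KLY+LYD^K-SYLY.
\]
As $\dot\iota=-U^{-1}[d,L]Y$, Lemma \ref{lem:var} applies with $h=-U^{-1}LY$ and $N=SYLY$. The operators $SY$ and $LY$ are odd, so $\str N=-\dot W$.

\emph{Case 3: $D_t=e^{-t\xi}D_0e^{t\xi}$,} so that $\dot\omega=[d,\xi]+[\omega,\xi]$. Put $b_0=0$, and for $m\geq1$
\begin{align*}
b_m&=\la(K\omega)^mK[\omega,\xi]\ra+\sum_{i+j=m-1}\la(K\omega)^iK\omega^2K(\omega K)^j\xi\ra,\\
s'_m&=\sum_{i+j=m}\la(K\omega)^iS(\omega K)^j\xi\ra .
\end{align*}
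The Leibniz rule gives
\[
[d,(K\omega)^mK]=\sum_{i+j=m}(K\omega)^i(1-S)(\omega K)^j+\sum_{i+j=m-1}(K\omega)^iK\omega^2K(\omega K)^j .
\]
Apply Lemma \ref{lem:stokes} to $(K\omega)^mK\xi$. The terms containing $1$ add up to $b_{m-1}$, the two with $i=0$ and $j=0$ producing the commutator $[\omega,\xi]$. Therefore
\[
\la(K\omega)^mK\dot\omega\ra=b_m+b_{m-1}-s'_m .
\]
Since $\Str(S\xi)=0$ in $\W_R$, we obtain $\dot W=-\Str(U^{-1}S\tilde U^{-1}\xi)$.

We also have $\dot\iota=-U^{-1}K[D,\xi]\iota$. By the third identity of \eqref{eq:ids},
\[
\xi\iota+\dot\iota=\iota N+Dh+hD^K,\qquad N=S\tilde U^{-1}\xi\iota,\quad h=U^{-1}K\xi\iota .
\]
The map $e^{t\xi}\iota$ has the fixed target $(\Omega_R,D_0)$ and the same torsion as $\iota$. Lemma \ref{lem:var} shows that this torsion has derivative $\str N=-\dot W$.
\end{proof}

\section{A parametrix adapted to a Morse function, and proof of Theorem \ref{thm:A}}\label{sec:morse}

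Let $f$ be a Morse function with distinct critical values. Choose open coordinate balls $B_q$ with disjoint closures around the critical points $q$, and smaller closed balls $B'_q\subset B_q$. Let $B$ and $B'$ be their unions, and put
\[
O=\{(x,y):f(x)>f(y)\}\cup\bigcup_qB_q\times B_q\subset M\times M .
\]

\begin{Lem}\label{lem:causal}
There is a parametrix $K$ whose kernel, away from the diagonal, is supported in $O$, and such that the kernel of $S$ has compact support in $O$.
\end{Lem}
\begin{proof}
Choose a metric. Away from the critical points, the unit tangent bundle contains the bundle of open hemispheres $\{df(v)>0\}$. Let $\psi_1$ be a Thom form of this bundle, extended by zero. Over $B_q$ let $\psi_2$ be a closed $(n-1)$-form with fibre integral one, obtained from a trivialization.

Over $B_q\setminus q$, the Gysin sequence gives $\psi_1-\psi_2=\theta+[d,\nu]$ with $\theta$ closed and pulled back from the base. Choose a function $\chi$ that is $0$ near $q$ and $1$ on a neighbourhood of the closure of $B_q\setminus B'_q$. The forms $\psi_1$ and $\psi_2+\chi\theta+[d,\chi\nu]$ glue to a form $\psi$ with fibre integral one. Its derivative is pulled back from a form supported in $B'$.

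Use the collar $(v,r)\mapsto(\exp_y(rv),y)$ of the boundary of $\FM_M(2)$. Let $K_0$ have kernel $\pm\varrho(r)\psi$, where $\varrho$ is a cutoff equal to one near $r=0$, and the sign is chosen so that $\sigma(K_0)=1$. If the support of $\varrho$ is small, this kernel is supported in $O$ away from the diagonal. Moreover $[d,K_0]=1-S_0$, where the kernel of $S_0$ is closed, smooth on $M\times M$, and compactly supported in $O$.

Cover this support by finitely many open products $P_i\times Q_i\subset O$. The Mayer--Vietoris complex $\bigoplus_J\Omega_c(P_J\times Q_J)$ of their intersections resolves the compactly supported forms on their union. By the K\"unneth formula, its subcomplex $\bigoplus_J\Omega_c(P_J)\otimes\Omega_c(Q_J)$ is quasi-isomorphic to it. Hence $S_0=S+[d,A]$, where $S$ is finite and both $S$ and $A$ have smooth kernels with compact support in $O$. Take $K=K_0+A$.
\end{proof}

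\begin{proof}[Proof of Theorem \ref{thm:general}]
A flat connection is trivial on a ball. By Proposition \ref{prop:inv} we may therefore assume that $\omega$ vanishes on $B$ and that $K$ is as in Lemma \ref{lem:causal}.

The integrand of $\la(K\omega)^k\ra$ can be nonzero at a configuration only if all points lie outside $B$ and $f(x_1)>\dots>f(x_k)>f(x_1)$. This is impossible, so $W_K(\omega)=0$.

It remains to show that $\log\tau(\iota_K)=0$. By compactness there is $\varepsilon>0$ such that
\begin{equation}\label{eq:gap}
f(x)>f(y)+\varepsilon
\end{equation}
whenever $y\notin B$ and one of the following holds:
\begin{itemize}
\item $(x,y)$ is in the support of the kernel of $S$;
\item $x\in B'$ and $(x,y)$ is in the support of the kernel of $K$.
\end{itemize}
Choose regular values $c_0<\dots<c_m$ with $c_0<\min f$, $c_m>\max f$ and $c_{j+1}-c_j<\varepsilon$. Choose them so that each slab $f^{-1}[c_j,c_{j+1}]$ contains at most one critical point, whose descending disc $\Sigma$ in the slab lies in $B'$. Put $M_j=\{f\leq c_j\}$, and let $F_j$ consist of the forms vanishing on the interior of $M_j$.

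The operator $K\omega$ preserves $F_j$, and $S\omega$ maps $F_j$ to $F_{j+1}$ by \eqref{eq:gap}. Choose $C$ by Lemma \ref{lem:sub}, and a triangulation in which the $M_j$ and the discs $\Sigma$ are subcomplexes. Then $I\iota_K$ is filtered and $D^K=d$ on $\gr C_R$. So $\log\tau(\iota_K)$ is the sum of the torsions of the maps
\[
(\gr_jC\otimes R,d)\longrightarrow C^\bullet(M_{j+1},M_j;\omega).
\]

If the slab has no critical point, the source is acyclic and defined over $\R$, and the target is the complex of a collar. The torsion is then zero.

Otherwise $M_j\cup\Sigma\to M_{j+1}$ is a simple homotopy equivalence. So we may compose with evaluation on $\Sigma$, which has zero torsion. As $\omega$ vanishes on $\Sigma$, the composite is $\alpha\mapsto\int_\Sigma U^{-1}\alpha$. For $\alpha\in F_j$ we have $U^{-1}\alpha=\alpha-K\omega U^{-1}\alpha$ with $U^{-1}\alpha\in F_j$. The second term vanishes on $\Sigma$ by \eqref{eq:gap}. The composite is thus $\alpha\mapsto\int_\Sigma\alpha$. It is defined over $\R$, so its torsion is zero.
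\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
For a propagator take $C=\operatorname{im}S$. The recursion for $\bw_K$ gives $\omega_a=e_a-K\omega\omega_a$, that is, $\omega_a=U^{-1}e_a$. Also $K(\omega)=0$ because $KS=K^2=0$, so $U^{-1}(1)=1$. Hence $\iota_K$ is the inclusion of the based complex \eqref{eq:min}. The image of $W_K$ in $\W_R$ is $W_K(\omega)$. Apply Theorem \ref{thm:general} to each finite-dimensional quotient $R$ of $\hat R$ by a power of its augmentation ideal.
\end{proof}

\section{Change of model, and proofs of Theorems \ref{thm:B} and \ref{thm:C}}

\subsection{Comparing symplectic models}
Two solutions of \eqref{eq:MC} with the same $\partial$ are \emph{gauge equivalent} if they are related by the exponential of a degree zero element of $\Omega\otimes\LL$. They are then the two ends of a solution on $M\times[0,1]$. The differential of the complex \eqref{eq:min} depends only on $\partial$, so the two solutions have the same torsion. They also induce the same map \eqref{eq:chen}.

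The next lemma is a variant of Stasheff's normalization argument \cite{Stasheff}, allowing generators of degree zero.

\begin{Lem}\label{lem:compare}
Let $(\partial,\bw)$ and $(\partial',\bw')$ be symplectic models of $M$. There is an isomorphism $\phi:(\LL,\partial)\to(\LL,\partial')$, with linear part the identity, such that $\phi(\mu)=\mu$ and $\phi\bw$ is gauge equivalent to $\bw'$.
\end{Lem}
\begin{proof}
Without the condition on $\mu$, this is the usual uniqueness of Chen models. The shortest term of $\bw'-\bw$ is closed, so it is a combination of the $e_a$ plus an exact form. One removes the first part by a change of generators and the second by a gauge transformation, and proceeds by induction on length.

Suppose now that $\phi(\mu)=\mu+\lambda+\cdots$, where $\lambda$ has length $w\geq2$ and the dots are longer words. We claim that $\lambda\in[V,\LL]$. A bracket $[\mu,l]$ of degree $1-n$ has $l\in\LL^0$. As $\LL^0$ is generated by elements of $V$, such a bracket lies in $[V,\LL]$ by the Jacobi identity. This gives the claim.

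Since $\varpi$ is nondegenerate, $\lambda=\zeta(\varpi)$ for a derivation $\zeta$ of degree $-1$ that kills $\mu$ and sends $V$ to words of length $w-1$. The derivation $[\partial',\zeta]$ raises length by at least $w-1$ and sends $\mu$ to $\lambda$. By \eqref{eq:MC}, it acts on any solution $\bw''$ for $\partial'$ as the infinitesimal gauge transformation with parameter $\zeta\bw''$. Composing $\phi$ with $\exp(-[\partial',\zeta])$ thus removes $\lambda$ and keeps the gauge class. The iteration converges.
\end{proof}

For such a $\phi$ put $J^a_b=\phi(x^a)_b$ and $j(\phi)=\str\log J\in|\A|^0$. The supertrace uses the parities of the $x^a$.

\begin{Lem}\label{lem:jac}
The map $\phi$ preserves the necklace bracket, and
\[
(\phi\otimes\phi)\,\delta_W=\delta_{\phi W+j(\phi)}\,\phi,\qquad
\log\tau(\phi\bw)=\phi\log\tau(\bw)-j(\phi).
\]
\end{Lem}
\begin{proof}
For degree reasons $\phi$ preserves the subalgebra generated by $V$. It fixes $\mu$, and hence $\varpi=\partial\mu=\partial'\mu$. So $\log\phi$ is a derivation of this subalgebra killing $\varpi$, and is therefore Hamiltonian \cite{K1}. It follows that $\phi X_a\phi^{-1}=X_{\phi a}$, and that $\phi$ preserves the bracket.

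For a derivation $X$ put $X'=\phi X\phi^{-1}$. The chain rule applied to $\phi X=X'\phi$ gives
\[
\phi(\JJ(X))\,\JJ(\phi)=X'(\JJ(\phi))+\JJ(\phi)\,\JJ(X').
\]
Multiplying by $\JJ(\phi)^{-1}$ and taking supertraces, we find
\[
\phi(\Div X)=\Div X'+X'(\str\log\JJ(\phi)).
\]
The variation of a Lie word $l$ under $x^b\mapsto x^b+v$ is given by the adjoint action of $l_b$ on $v$, by induction on length. Hence $\JJ(\phi)=\tD J$. As $\phi$ commutes with $\tD$, the first formula follows.

Finally, $(\phi\bw)_b=\sum_a\phi(\bw_a)J^a_b$. So the basis of \eqref{eq:min} changes by the image of $J$ over $\hat R$. The parity of $e_a$ is opposite to that of $x^a$, which gives the second formula.
\end{proof}

\subsection{Putting the results together}
\begin{proof}[Proof of Theorem \ref{thm:B}]
Choose $\phi$ from $\bw_K$ to $\bw$ as in Lemma \ref{lem:compare}. By Lemma \ref{lem:jac} it is an isomorphism of complexes that preserves the bracket and takes $\delta_{W_K}$ to $\delta_{W'}$, where $W'=\phi W_K+j(\phi)$. By Theorem \ref{thm:A} and Lemma \ref{lem:jac},
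\[
W'=-\log\tau(\phi\bw_K)=-\log\tau(\bw)\quad\text{in }\W .
\]
The map \eqref{eq:chen} is natural in $\phi$ and gauge invariant. This proves the first assertion.

For the second, fix a smooth triangulation. The definition of $\log\tau(\bw)$ and Lemmas \ref{lem:compare} and \ref{lem:jac} apply unchanged to piecewise smooth forms. These contain the rational polynomial forms, so we may use a Chen model with rational polynomial coefficients. Its $\partial\mu$ is a Lie series in $V$. Each term of length at least three is $\zeta(\varpi)$ for a length-increasing derivation $\zeta$ of degree zero, so successive changes of generators make the model symplectic. Parallel transport is polynomial in each word length. Hence $I$ and $\log\tau(\bw)$ are rational, as are $\partial$ and $\varpi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We may take $f$ smooth. If $\bw$ is a symplectic model of $M$, then $f^*\bw$ is one of $M'$, with the same $\partial$ and $\varpi$. Additivity gives
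\[
\log\tau(f^*\bw)=\log\tau(\bw)+\log\tau(f).
\]
The first assertion now follows from Theorem \ref{thm:B}.

Let $f$ be a homotopy equivalence, and let $R$ be a quotient of $\hat R$ as above. The holonomy group $\Gamma\subset\exp\fg$ is finitely generated, torsion-free and nilpotent. The Whitehead group of such a group vanishes \cite{FH}. The image of $\log\tau(f)$ in $\W_R$ is computed from the image in $\mathrm{Wh}(\Gamma)$ of the Whitehead torsion of $f$. So it is zero for each $R$, and $\log\tau(f)=0$.

Now let $n\geq4$. By \eqref{eq:degree} there are no terms of loop order $\geq2$ in the degree of a Maurer--Cartan element. So both $\IBL$-structures are dg Lie bialgebras, with cobrackets of the form $\delta_W$. Choose propagators on $M$ and $M'$, and pull back the model of $M$ by $f$. Lemmas \ref{lem:compare} and \ref{lem:jac} then identify the two complexes and their brackets. By Theorem \ref{thm:A}, the two series $W$ differ by a boundary $\partial W_1$ and words of length one.

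Thus the two one-loop terms differ by $\partial h$, where $h$ is the graded symmetrization of $\frac12\tD W_1$. Apply the gauge transformation generated by $h$ to the Maurer--Cartan element. All resulting terms other than $\partial h$ have loop order $\geq2$, and so vanish by \eqref{eq:degree}. The two Maurer--Cartan elements are therefore gauge equivalent. Gauge equivalent elements give homotopy equivalent twisted structures \cite{CFL}.
\end{proof}

\section{Examples, and proof of Theorem \ref{thm:D}}

\subsection{Manifolds with the cohomology of $S^1\times S^{n-1}$}
Let $n\geq3$ and suppose that $H^\bullet(M)\cong H^\bullet(S^1\times S^{n-1})$. The generators are $x,y,\mu$, of degrees $0$, $2-n$, $1-n$. We take $x$ dual to a primitive integral class. For degree reasons $\partial x=\partial y=0$, and in a symplectic model $\partial\mu=\pm[x,y]$. Thus $\hat R=\R[[x]]$.

Let $\Delta_j(t)$ be the order of the $j$-th real homology of the infinite cyclic cover. Choose the generator $t$ to act on the coefficients by $e^x$, and put
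\[
\rho(t)=\prod_j\Delta_j(t)^{(-1)^j},\qquad r(u)=\frac d{du}\log\rho(e^u),\qquad \kappa=1-(-1)^n .
\]
We have $\fh^0=\R[[x]]/\R$, and $\fh^{2-n}$ consists of the cyclic words $|p(x)y|$. Identify $|p(x)y|$ with the vector field $p\,\partial_x$. Up to an overall sign, the bracket is then the bracket of vector fields and their action on functions.

\begin{Prop}\label{prop:circle}
We have $W_K=\log(x^{-\kappa}\rho(e^x))$ in $\W$. Modulo functions of $x_1$ alone or of $x_2$ alone,
\begin{equation}\label{eq:r}
\delta(p\,\partial_x)=\big(p(x_1)-p(x_2)\big)\,r(x_1-x_2).
\end{equation}
\end{Prop}
\begin{proof}
The complex \eqref{eq:min} has differential $\pm x$ in degrees $(0,1)$ and $(n-1,n)$, and no other. So it is acyclic over $\R((x))$, and hence so is the simplicial complex. Normalize the torsion of acyclic complexes so that multiplication by $a$ in degrees $(j,j+1)$ has torsion $a^{(-1)^j}$. The two complexes then have torsions $x^\kappa$ and $\rho(e^x)$, up to a constant times $e^{mx}$. Therefore $\log\tau(\bw_K)=\log(x^\kappa/\rho(e^x))$, and Theorem \ref{thm:A} gives $W_K$.

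Put $Q=(p(x_1)-p(x_2))/(x_1-x_2)$. The derivation $X=X_{|py|}$ sends $x$ to $p(x)$ and kills $[x,y]$. So it sends $y$ to $-Q\cdot y$, where $x_1$ and $x_2$ act by left and right multiplication. Hence $\Div X=Q-(-1)^nQ=\kappa Q$. Also $\tD W=W(x_1-x_2)$, so
\[
X(\tD W)=\big(p(x_1)-p(x_2)\big)\Big(r(x_1-x_2)-\frac{\kappa}{x_1-x_2}\Big).
\]
Adding the two terms gives \eqref{eq:r}.
\end{proof}

For zero-surgery on a knot, $\rho=(t-1)^2/\Delta(t)$, which gives \eqref{eq:knot}. For $S^1\times S^2$, formula \eqref{eq:r} sends $t^k\partial_x$ to $2\sum_{0<j<k}t_1^jt_2^{k-j}$ for $k\geq1$. This is what one expects from cutting a $k$-fold loop, and is a check on the relative sign in \eqref{eq:delta}.

\subsection{Realizing torsions}
Let $M$ be arbitrary, of dimension $n\geq3$. Let $g=\sum k_i\gamma_i\in\Z[\pi_1M]$ have augmentation one, and put $\bar g=\sum k_i\gamma_i^{-1}$. Attach to $M\times[0,1]$ an oriented $1$-handle, giving a new generator $a$ of the fundamental group. Then attach a $2$-handle along $\prod_i\gamma_ia^{k_i}\gamma_i^{-1}$.

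This gives a cobordism from $M$ to a manifold $M_g$. It retracts onto $M$, with $a\mapsto1$. Over $\Z[\pi_1M]$, its handle complex relative to $M$ is multiplication by $g$ in degrees $(1,2)$. Its dual handle complex relative to $M_g$ is multiplication by $\pm\bar g$ in degrees $(n-1,n)$. So $M_g\to M$ is an integral homology equivalence of degree one. By Theorem \ref{thm:C},
\begin{equation}\label{eq:real}
W_{M_g}=W_M-\log g+(-1)^n\log\bar g .
\end{equation}
(The opposite convention for holonomy interchanges $g$ and $\bar g$, which is immaterial below.)

The elements $\log g$ span a dense subspace of the augmentation ideal of $\hat R$. So the differences $W_{M_g}-W_M$ span a dense subspace of the $(-1)^{n+1}$-eigenspace of the antipode on $\W$. This eigenspace is nonzero whenever $H^1(M)\neq0$.

\begin{proof}[Proof of Theorem \ref{thm:D}]
For $k\geq2$ let $M_k$ be obtained from $S^1\times S^{n-1}$ with $g=kt-(k-1)$. By \eqref{eq:real},
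\[
\rho_k(t)=(t-1)^\kappa\, g(t)^{-1}g(t^{-1})^{(-1)^n}.
\]
So $r_k$ is meromorphic, with simple poles at $\pm\log\frac k{k-1}+2\pi i\Z$. For odd $n$ it also has simple poles at $2\pi i\Z$. It has no others.

We claim that the kernel of $\delta$ on $\fh^{2-n}$ is $\R\partial_x$. Put $b=r_k'$ and $x_{1,2}=s\pm u/2$. Applying $\partial_{x_1}\partial_{x_2}$ to \eqref{eq:r}, we see that $p\,\partial_x$ is in the kernel if and only if
\begin{equation}\label{eq:ker}
\big(p'(x_1)+p'(x_2)\big)b(u)+\big(p(x_1)-p(x_2)\big)b'(u)=0 .
\end{equation}

For even $n$, $b$ is a nonzero power series, say with leading term $b_mu^m$. The coefficient of $u^m$ in \eqref{eq:ker} is $(m+2)b_mp'(s)$. So $p'=0$.

For odd $n$, $b$ is even, and we write $b=-2(u^{-2}+b_0+\cdots)$. The coefficient of $u^0$ in \eqref{eq:ker} gives $p'''=\nu^2p'$ with $\nu^2=-12b_0$. If $p'\neq0$, equation \eqref{eq:ker} becomes
\[
\cosh(\nu u/2)\,b+\nu^{-1}\sinh(\nu u/2)\,b'=0 .
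\]
So $b$ is a multiple of $\sinh(\nu u/2)^{-2}$, or of $u^{-2}$ if $\nu=0$. Its poles then lie on a line through the origin. But $b$ has poles at both $2\pi i$ and $\log\frac k{k-1}$. This proves the claim.

Let $\Psi:\fh(M_k)\to\fh(M_l)$ be an isomorphism of graded Lie bialgebras. It is continuous by our conventions; equivalently, it is dual to an isomorphism of the cyclic homologies. By the claim, $\Psi\partial_x=\lambda\partial_x$ for a real $\lambda\neq0$. Rescale the coordinate on the target so that $\Psi\partial_x=\partial_x$. This replaces $r_l(u)$ by $\lambda r_l(\lambda u)$.

Identify $\fh^0$ with $\R[[x]]$ by differentiation. There $\Psi$ is a continuous automorphism commuting with $\partial_x$. Its transpose is multiplication by a unit of the polynomial ring $\R[\partial_x]$, so $\Psi$ is a scalar $c\neq0$ on $\fh^0$. Also, $[\partial_x,x\partial_x]=\partial_x$ forces $\Psi(x\partial_x)\in x\partial_x+\R\partial_x$. Comparing $\partial_{x_1}\partial_{x_2}\delta(x\partial_x)$ on the two sides gives
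\[
\big(\lambda u\,r_l(\lambda u)\big)''=c^2\big(u\,r_k(u)\big)'' .
\]
So the nonzero poles of $r_l$ are $\lambda$ times those of $r_k$. Their imaginary parts give $|\lambda|=1$, and their real parts then give $k=l$.
\end{proof}

\section{Discussion}

\subsection{What remains open}
For $n\geq4$, the results above determine the whole $\IBL$-structure from a Chen model and its torsion. For $n=3$ they determine the Lie bialgebra on cohomology, but say nothing about graphs with two or more loops. We have also worked modulo words of length one. These do not affect the reduced cobracket, but they do enter the version for manifolds with a nonvanishing vector field \cite[Theorem 1.5]{NW}. There one expects the torsion to be refined by the Euler structure of the vector field.

\subsection{Outlook, and a conjecture}
The one-loop term also enters the real models of configuration spaces of \cite{CW}. Homotopy invariance of those models is known for $n\geq4$ when $H^1(M)=0$ \cite{CW} (see also \cite{Idrissi}), where the term vanishes. Theorem \ref{thm:C} suggests that this hypothesis can be dropped.

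\begin{Conj}
Homotopy equivalent closed oriented manifolds of dimension at least four have configuration spaces with quasi-isomorphic de Rham algebras.
\end{Conj}

A proof along the present lines would need two further steps, which we have not carried out. One is to compare smooth propagators with the semi-algebraic ones of \cite{CW,NW}. The other is to lift the gauge equivalence of Theorem \ref{thm:C} from ribbon graphs to the graph complex of \cite{CW}.

\end{document}
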